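\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\P{\mathbf P}\def\E{\mathbf E}\def\Q{\mathbf Q}
\def\eps{\varepsilon}\def\cL{\mathcal L}\def\cR{\mathcal R}\def\cH{\mathcal H}
\def\cB{\mathcal B}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\fm{\mathfrak m}
\def\sh{\mathsf h}\def\sm{\mathsf m}\def\sV{\mathsf V}\def\sj{\mathsf j}
\def\sq{\mathsf q}\def\sB{\mathsf B}\def\sr{\mathsf r}\def\ind{\mathbf 1}
\def\av#1{\langle #1\rangle}

\title{Weak shocks and Burgers' equation for lattice gases\\
with neither attractivity nor a convex flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider one-dimensional lattice gases with finitely many states per site, one conserved quantity and product equilibria, near a density at which the flux has nonzero curvature. The dynamics need not be attractive, the flux may have inflection points elsewhere, and no viscosity is added. Perturbations of size $N^{-\beta}$ are shown to follow the entropy solution of Burgers' equation, for all times and every $0<\beta<1/2$. For bounded spins this proves the universality conjecture of Sepp\"al\"ainen and of T\'oth and Valk\'o. We also treat the endpoint $\beta=0$: for profiles of small but fixed amplitude, the Eulerian hydrodynamic limit exists for all times and is the entropy solution.
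\end{abstract}

\section{Introduction}

Sepp\"al\"ainen \cite{S} perturbed an equilibrium of Hammersley's process by $N^{-\beta}$ on a region of length $N$ and observed it at times of order $N^{1+\beta}$. For $0<\beta<1/2$ he obtained the entropy solution of Burgers' equation, and he conjectured that essentially any particle system with one conservation law and a curved flux does the same. T\'oth and Valk\'o \cite{TV} confirmed this for deposition models which need not be attractive, for $\beta<1/5$ and before the first shock. Xu and Zhao \cite{XZ} reached $\beta<1/3$ for a generalized exclusion process, again before the first shock.

Shocks are also the obstacle under Eulerian scaling, which is the case $\beta=0$. Coupling passes through them but needs attractivity \cite{R,BGRS}. Yau's method \cite{Y} needs a smooth solution. The method of Fritz \cite{F,FT} needs a symmetric part whose strength grows with $N$.

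Here we pass through shocks in the whole range $0\le\beta<1/2$, for fixed rates. The only assumption on the flux $\Phi$ is the one in the conjecture: $\Phi''(v_0)\ne0$ at the unperturbed density. We work on the line and with bounded spins, so the unbounded zero range and bricklayers' models of \cite{TV} are not covered.

The particle system supplies one entropy inequality, the thermodynamic one. For a convex flux, one inequality selects the entropy solution among weak solutions \cite{P,DOW}. For a general flux it does not \cite{LF}. Small data do not remove this difficulty by themselves, because without attractivity there is no maximum principle. A weak shock might feed a narrow excursion of large amplitude, at which a nonclassical shock could sit. Three ideas deal with this and with the range of $\beta$.

First, the one-block estimate holds simultaneously along all Lipschitz paths in space-time. It follows that every corner of the height function, on any scale, dissipates entropy at a definite rate. Second, an induction on scales shows that weak waves cannot supply enough entropy to sustain the widest excursion. Third, to reach $\beta=1/2$ we replace block averages by the conditional law of two spins given the spins on their left. Let $m$ be its mean and $V$ its covariance. Entropy weighted by a function of the height then has a production term proportional to $m^4+3m^2V+3V^2$, and this form is positive definite.

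Several ingredients have predecessors. Testing an entropy inequality with a function of the height is due to De Lellis, Otto and Westdickenberg \cite{DOW}, with a quantitative version in \cite{LO}. The corner lemma is related to the regularity of functions that solve a Hamilton--Jacobi equation in both time directions \cite{BCJS}. We use Dafermos' relative entropy \cite{D} and a version of Tartar's commutation relation \cite{T}. Microscopic and macroscopic entropy were compared by Kosygina \cite{K}, and $m$ is a lattice analogue of F\"ollmer's drift \cite{Fo}.

Section 2 describes the models and Section 3 states the results. Section 4 contains the estimate along paths. Sections 5 and 6 prove the two theorems and are independent of each other.

\section{Preliminaries}

\subsection{The models}

Let $S$ be a finite set and let $z:S\to\Z$ have as its range an integer interval with endpoints $z_{\min}<z_{\max}$. For $\eta\in S^\Z$ write $z_x=z(\eta_x)$, and use subscripts in the same way for other functions on $S$. Let $\cL$ be a Markov generator on $S^2$, with rates $c$, which conserves $z_1+z_2$. The process has generator $L=\sum_x\cL_{x,x+1}$. We write $\pi^2=\pi\otimes\pi$ and assume:
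\begin{itemize}
\item[(A)] The moves of $\cL$, with their direction ignored, connect each level set of $z_1+z_2$.
\item[(B)] There are a probability $\pi>0$ and a function $\varphi$ on $S$ such that
$\pi^2(\cL G)=\pi^2((\varphi_2-\varphi_1)G)$ for all $G$.
\end{itemize}
Condition (B) says that the product of the measures $\pi$ is stationary. All models of \cite{TV} with bounded occupation number satisfy (A) and (B). After grouping consecutive sites into one spin, so does any exclusion process with finite range speed change, Bernoulli equilibria and strictly positive rates for allowed nearest neighbour jumps to the right.

\subsection{Equilibrium states and flux}

Let $\pi_v=e^{\theta z-F}\pi$ be the tilted probability with mean $v$, where $\theta=\theta(v)$ and $F=F(v)$. The map $v\mapsto\pi_v$ is algebraic and extends smoothly to $[z_{\min},z_{\max}]$. Multiplication by a function of $z_1+z_2$ commutes with $\cL$, so (B) holds for every measure whose density with respect to $\pi^2$ is such a function. We denote by $\Pi\nu$ the measure of this kind which gives $z_1+z_2$ the same law as $\nu$ does.

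The current is $j=\cL z_2$. The flux, entropy and entropy flux are
\[
\Phi(v)=\pi_v^2(j)=\pi_v(\varphi\,(z-v)),\qquad I(v)=H(\pi_v|\pi),\qquad q(v)=\theta\Phi(v)-\pi_v(\varphi).
\]
They are continuous on the closed interval, and $I'=\theta$, $q'=I'\Phi'$.

\subsection{Heights and Dirichlet forms}

The height function satisfies $h(s,x)-h(s,x-1)=z_x(s)$ and $h(0,0)=0$. A move on the bond $(x,x+1)$ changes only $h(s,x)$, so $Lh(x)=-j(\eta_x,\eta_{x+1})$. For a density $f$ with respect to the product of the $\pi$, put
\[
D_x(f)=\tfrac12\int\sum_{\eta'}c(\eta,\eta')\big(\sqrt{f(\eta')}-\sqrt{f(\eta)}\big)^2d\pi,
\]
where the sum is over the moves on $(x,x+1)$. This quantity decreases when one passes to a marginal. Conditioning on other sites and averaging leaves it unchanged.

\section{The main results}

Fix $v_0\in(z_{\min},z_{\max})$ and put $a_0=\Phi(v_0)$, $b_0=\Phi'(v_0)$, $c_0=\Phi''(v_0)$. We assume $c_0\ne0$. Below, $\phi$ denotes a smooth function with compact support.

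\begin{theorem}\label{t1}
There is $A_0>0$ with the following property. Let $v^{\rm in}$ be measurable with $|v^{\rm in}-v_0|\le A_0$. Start the process from the product measure with marginals $\pi_{v_x}$, where $v_x$ is the average of $v^{\rm in}$ on $[x/N,(x+1)/N]$. Then for all $t\ge0$ and all $\phi$,
\[
\frac1N\sum_x\phi(x/N)\,z_x(Nt)\ \longrightarrow\ \int\phi(X)v(t,X)\,dX
\]
in probability, where $v$ is the entropy solution of $\partial_tv+\partial_X\Phi(v)=0$ with initial value $v^{\rm in}$.
\end{theorem}

\begin{theorem}\label{t2}
Let $0<\beta<1/2$ and $u_0\in L^2(\R)$. Let $u$ be the entropy solution of $\partial_tu+\frac{c_0}2\partial_Xu^2=0$ with initial value $u_0$, given by the Hopf--Lax formula. Suppose that the initial laws have relative entropy $O(N^{1-2\beta})$ with respect to the product of the $\pi_{v_0}$. If
\[
N^{\beta-1}\sum_x\phi\Big(\frac{x-b_0N^{1+\beta}t}N\Big)\big(z_x(N^{1+\beta}t)-v_0\big)\ \longrightarrow\ \int\phi(X)u(t,X)\,dX
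\]
in probability for all $\phi$ at $t=0$, then the same holds at every $t>0$.
\end{theorem}

\noindent{\sl Remarks.} (1) Theorem \ref{t2} applies to product measures with profile $v_0+N^{-\beta}u_0(x/N)$, where $u_0$ is continuous and compactly supported. It does not require local equilibrium at time zero. (2) At $\beta=1/2$ equilibrium fluctuations are as large as the perturbation, so the range is optimal.

\medskip
\noindent{\bf Conventions for the proofs.} By a shift of $z$, a reflection of space and a change of the time unit, we take
\[
v_0=0,\qquad\pi=\pi_0,\qquad\pi(\varphi)=0,\qquad c_0=1.
\]
Put $\chi=\pi(z^2)$. Then $\pi(\varphi z)=a_0$ and $\pi(\varphi z^2)=\chi b_0$. Fix a small $\delta_0>0$ such that $\Phi''\ge1/2$ on $[-\delta_0,\delta_0]$.

We run the process on $[-3N^2,3N^2]$. On the two outer bonds the missing spin is an independent sample from $\pi$. By (B) the product of the $\pi$ remains stationary; $\P_\pi$ is the stationary path law. Since the rates are bounded, this change is invisible on $[-N^2,N^2]$ up to times $o(N^2)$, with probability tending to one.

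\section{The one-block estimate along paths}

\subsection{A single block}

\begin{lemma}\label{block}
There are $a\in(0,1/5]$ and $C$ such that the following holds. Let $f$ be a density of $\ell+1$ consecutive spins and $D=\sum_xD_x(f)$. Let $\hat\nu$ be the empirical law of the $\ell$ neighbouring pairs and $u=\hat\nu(z_1)$. Then
\[
\P_f\big(\|\hat\nu-\pi_u^2\|>C\ell^{-a}\big)\le Ce^{-\sqrt\ell}+C\ell^2D .
\]
The law of each neighbouring pair is within $C\ell\sqrt D$ of $\E_f\hat\nu$.
\end{lemma}

\begin{proof}
Consider three $\sigma$-fields $\mathcal A$. One consists of the permutation invariant events. The other two are generated by the sums $z_x+z_{x+1}$ over odd, respectively even, $x$, together with the unpaired spins. In each case
\[
\|\sqrt f-\E_\pi(\sqrt f\,|\mathcal A)\|_2^2\le C\ell^2D .
\]
For the last two this follows from (A) and tensorization. For the first, (A) bounds the Dirichlet form of a transposition of neighbours by $CD_x$, and these transpositions have spectral gap of order $\ell^{-2}$ \cite{DS}. The first case gives the last assertion. In all three cases, $\P_f(E)\le2\sup\P_\pi(E|\mathcal A)+C\ell^2D$ for every event $E$.

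Azuma's inequality under the three conditional laws now gives
\[
\|\hat\nu-\hat\nu_1\otimes\hat\nu_1\|+\|\hat\nu-\Pi\hat\nu\|\le C\ell^{-1/5}
\]
outside an event of the stated probability. Here $\hat\nu_1$ is the first marginal. If the left side vanishes, then $\hat\nu_1/\pi$ is a function $y$ of $z$, and $y(i)y(i')$ depends only on $i+i'$. Hence $y$ is geometric or is carried by one endpoint, so $\hat\nu=\pi_u^2$. The functions of $\hat\nu$ involved are continuous and semialgebraic on a compact set. By \L ojasiewicz's inequality \cite[Cor.~2.6.7]{BCR}, $\|\hat\nu-\pi_u^2\|$ is bounded by a constant times a positive power of the left side.
\end{proof}

\subsection{The cost of a path}

Let $\ell$ be large and $\bar h(s,x)=\ell^{-1}\sum_{i=1}^\ell h(s,x+i)$. Let $\hat\nu_x$ and $u_x$ refer to the block starting at $x+1$. Then $u_x=\bar h(x)-\bar h(x-1)$ and $L\bar h(x)=-\hat\nu_x(j)$. For integer $n$ define
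\[
e(n,x)=|\bar h(n+1,x)-\bar h(n,x)+\Phi(u_x(n))|+C/\ell .
\]
Everything below also holds if the integer times are shifted by a constant. Fix an integer $\Lambda\ge\max|\Phi'|$. A \emph{path} is a finite sequence $(n,x_n)$ with $|x_{n+1}-x_n|\le\Lambda$. Its \emph{cost} is $\sum e(n,x_n)$.

Put $W=\ell^5$ and divide space-time into $W\times W$ \emph{cells}. For a square $B$ in the grid of side $r\in W\mathbb N$, let $\mathrm{Def}(B)$ be the largest cost that one path collects inside $B$.

\begin{lemma}\label{paths}
For every path law $\Q$ and every finite family $\mathcal Q$ of such squares,
\[
\E_\Q\sum_{B\in\mathcal Q}\big(\mathrm{Def}(B)-C\ell^{-a}r\big)_+\le\ell^4\big(H(\Q|\P_\pi)+|\mathcal Q|e^{-r/W}\big).
\]
\end{lemma}

\begin{proof}
We have $e(n,x)\le\int_n^{n+1}|\hat\nu_x(j)-\Phi(u_x)|\,ds+\mathcal N(n,x)$, where
$\mathcal N=|M|+C(1+\mathcal P)/\ell$. Here $M$ is the martingale increment of $\bar h(x)$, and $\mathcal P$ counts the moves at the two ends of the block during $[n,n+1]$.

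Let $K$ be an interval of $W$ sites. A union bound in Lemma \ref{block} gives
\begin{equation}\label{static}
\E_f\max_{x\in K}|\hat\nu_x(j)-\Phi(u_x)|\le C\ell^{-a}+C\ell^3\sum_{\operatorname{dist}(y,K)\le\ell}D_y(f).
\end{equation}
Next take $i$ disjoint such intervals, with one site and one sign for $M$ in each. Each bond is used at most twice, the jumps are $O(1/\ell)$ and the total rate is $O(i\ell)$. The exponential martingale, summed over the $(2W)^i$ choices, gives $\E\exp(\sqrt\ell\sum_K\max_K\mathcal N)\le(CW)^i$ from any starting configuration. By Jensen's inequality and the Markov property, for any set $\mathcal C$ of cells and $0<\kappa\le1$,
\begin{equation}\label{noise}
\E\exp\Big(\kappa\sum_{\mathcal C}\sum_n\max_x\mathcal N(n,x)\Big)\le\exp(C\kappa\ell^{-a}W|\mathcal C|).
\end{equation}
The inner sum and the maximum range over the cell.

Let $\mathcal E(\mathcal C)=\sum_{\mathcal C}\sum_n\max_xe(n,x)$ and $\kappa=\ell^{-4}$. The Feynman--Kac bound \cite[App.~1, Lemma 7.2]{KL} states that
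\[
\log\E_\pi e^{\int U_s\,ds}\le\int\sup_f\Big(\E_fU_s-\sum_xD_x(f)\Big)ds .
\]
Since $\kappa\ell^3\to0$, this bound, (\ref{static}), (\ref{noise}) and the Schwarz inequality give
\[
\E_\pi e^{\kappa\mathcal E(\mathcal C)}\le\exp(C\kappa\ell^{-a}W|\mathcal C|).
\]
Call the set of cells met by a path its \emph{tube}. Inside $B$ there are at most $e^{Cr/W}$ tubes, each with at most $Cr/W$ cells. We have
\[
e^{\kappa(\mathrm{Def}(B)-C_1\ell^{-a}r)_+}\le1+e^{-C_1\kappa\ell^{-a}r}\sum_{\text{tubes }\mathcal C}e^{\kappa\mathcal E(\mathcal C)} .
\]
Multiply over $B$, expand and take expectations. Since $1/W\le\kappa\ell^{-a}$, the result is at most $(1+e^{-r/W})^{|\mathcal Q|}$ for large $C_1$. The entropy inequality finishes the proof.
\end{proof}

\subsection{Corners}

Fix a compact interval $J$ on which $\Phi''\ne0$, and let $[v]_J$ be the point of $J$ nearest to $v$. Put $U_r(s,x)=(h(s,x+r)-h(s,x))/r$. We call $(s,x)$ an \emph{$(r,\sigma)$-corner} if
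\[
\big|[U_r(s,x)]_J-[U_r(s,x+r)]_J\big|\ge\sigma .
\]
At any other point, $|[U_r]_J-[U_{2r}]_J|\le\sigma$.

\begin{lemma}\label{corner}
Let $\sigma$ be small, let $\ell$ be the power of two in $[\sigma^{-6/a},2\sigma^{-6/a})$, and let $r\ge\ell^6$. Consider $(r,\sigma)$-corners at integer times $n\ge Cr/\sigma$, where $C=C(J)$.
\begin{itemize}
\item[(a)] Within distance $Cr/\sigma$ of each corner there is a path of cost at least $\sigma^3r/C$.
\item[(b)] Let $r$ be a power of two and $B$ a rectangle with sides at least $r/\sigma$. The $\Q$-expected number of corners in $B$ is at most
$\sigma^{-C}\big(rH(\Q|\P_\pi)+|B|e^{-r/W}\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $k\in J$ let $g_k(n,x)=\bar h(n,x)-kx+n\Phi(k)$. Since $|u_{x+1}-u_x|\le C/\ell$,
\[
\big|g_k(n+1,x)-g_k(n,x\mp\Lambda)-\{\pm\Lambda(u_x-k)+\Phi(k)-\Phi(u_x)\}\big|\le e(n,x).
\]
The expression in braces is nonnegative for one sign and nonpositive for the other. So from any point, in either time direction, there is a path along which $g_k$ does not increase, up to a total error bounded by the cost of a path. There is also one along which it does not decrease.

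Translate so that the two intervals of the corner are $[-r,0]$ and $[0,r]$ at time $0$, and $\bar h(0,0)=0$. Suppose that the slope increases; in the other case exchange minima with maxima and reverse the time direction. There is an interval $J'$ of length $\sigma/5$, at distance at least $\sigma/5$ from the complement of $J$, such that $g_k(0,\pm r)\ge\sigma r/3$ for $k\in J'$. Choose an integer $s$ with $s\Phi''<0$ and $|s|\approx C_1r/\sigma$. Choose $\sigma'=c\sigma^2$ so small that $|g_{k'}-g_k|\le\sigma r/10$ whenever $|k'-k|\le\sigma'$, at all points reached from $[-r,r]$ in $|s|$ steps. Let $\Delta$ be the largest cost of a path in a square containing these points. We may assume $\Delta\le\sigma r/100$.

Fix $k\in J'$. From $(0,\pm r)$ draw two paths up to time $s$ along which $g_k$ does not decrease, and call them walls. Within $2\Lambda$ of a wall, $g_{k'}\ge\sigma r/10$. Let $M_0(k')\le0$ be the minimum of $g_{k'}$ on $[-r,r]$ at time $0$. Let $M_s(k')$ be its minimum between the walls at time $s$. A nonincreasing path from the first minimizer cannot cross a wall, so $M_s\le M_0+\Delta$. The same argument from the second minimizer gives $M_0\le M_s+\Delta$.

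The function $M_s-s\Phi$ is concave. Hence
\[
M_0(k+\sigma')+M_0(k-\sigma')-2M_0(k)\le-|s|\sigma'^2\min_J|\Phi''|+4\Delta .
\]
But $M_0$ is $r$-Lipschitz, so the average of the left side over $J'$ is at least $-10r\sigma'^2/\sigma$. For large $C_1$ this gives (a).

By (a), each corner is within $Cr/\sigma$ of a square of side $r$ with $\mathrm{Def}\ge c\sigma^5r$. This is much larger than $\ell^{-a}r$. Each square accounts for at most $Cr^2/\sigma^2$ corners, so Lemma \ref{paths} gives (b).
\end{proof}

\section{Proof of Theorem \ref{t1}}

\subsection{Properties of the limit points}

By finite speed of propagation we may assume that $v^{\rm in}$ has compact support. Let $|v^{\rm in}|\le A$. The functions $h(Nt,\lfloor NX\rfloor)/N$ are tight for locally uniform convergence, and their limits are Lipschitz. Fix a function in the support of a limit law. We denote it again by $h$ and put $u=h_X$. At each time $u$ has compact support, and $u(0,\cdot)=v^{\rm in}$. We have to show that $h$ is the Hopf--Lax solution.

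\begin{lemma}\label{limit}
\begin{itemize}
\item[(a)] $h_t+\Phi(u)=0$ almost everywhere.
\item[(b)] $\fm=-\partial_tI(u)-\partial_Xq(u)$ is a nonnegative measure on $\{t>0\}$, and the weak limit of $I(u(t,\cdot))$ as $t\downarrow0$ is at most $CA^2$.
\item[(c)] Let $J=[-\delta_0,\delta_0]$ and let $\sigma$ be small. If $h$ has an $(r,2\sigma)$-corner at a time $t\ge Cr/\sigma$, then the ball of radius $Cr/\sigma$ around it has $\fm$-measure at least $\sigma^Cr$.
\end{itemize}
\end{lemma}

\begin{proof}
Along a subsequence there are events $E_N$, of probability at least $1/N$, on which the rescaled heights converge to $h$. Let $\Q=\P(\cdot|E_N')$, where $E_N'\subset E_N$ and $\P(E_N')\ge e^{-\mathcal IN-o(N)}$. Then $H(\Q|\P_\pi)\le CN$.

Under $\Q$ the process has predictable rates $\tilde c$. With $\mathfrak e(y)=y\log y-y+1$, the entropy $H(\Q|\P)$ is the initial relative entropy plus $\E_\Q\int\sum c\,\mathfrak e(\tilde c/c)\,ds$. For $\lambda>0$,
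\begin{equation}\label{young}
\tilde c\log y\le\lambda^{-1}\big(c\,\mathfrak e(\tilde c/c)+c\,(y^\lambda-1)\big).
\end{equation}
Let $f$ be the density at time $s$ under $\Q$. Differentiate its entropy and use (\ref{young}) with $\lambda=1/2$. This gives $\int\sum_xD_x(f)\,ds\le CN$.

\emph{Local equilibrium.} Apply Lemma \ref{corner}(b) to dyadic $r\in[k,\delta N]$, with $\sigma_r=\log^{-2}r+\log^{-2}(N/r)$. On a compact macroscopic set in $\{t>0\}$, the mean distance between $[U_r]_J$ at the two extreme scales is at most
\[
C\sum_r\Big(\sigma_r+\sigma_r^{-C}\big(r/N+e^{-\sqrt r}\big)\Big).
\]
This tends to zero as $k\to\infty$ and $\delta\to0$. The algebraic function $\Phi''$ has finitely many zeros. So, up to a constant, $v$ is uniformly approximated by finite sums of functions $[v]_J$. Hence $U_k\to u$ in space-time mean, as $N\to\infty$ and then $k\to\infty$.

Now apply Lemma \ref{block} to the law of a block given any set of spins on one side of it. We find that the conditional law of two neighbours, given any set of spins on one side of them, converges to $\pi^2_{u(t,X)}$ in space-time mean. In particular (a) holds.

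\emph{Entropy in an interval.} Let $f$ now be the marginal density on $[x,y]$, and differentiate its entropy. With $\lambda=1/2$ in (\ref{young}), and by (B), the inner bonds contribute at most
\[
-2\sum D_i(f)+\E_\Q(\varphi_y-\varphi_x)+2\,\E_\Q\sum c\,\mathfrak e(\tilde c/c).
\]
For the bond $(y,y+1)$, let $\nu$ be the law of its spins given $\eta_x,\dots,\eta_{y-1}$, and let $f_1$ be the density of the first marginal of $\nu$. Apart from its $\mathfrak e$-term, this bond contributes at most $\E_\Q\,\lambda^{-1}\nu(f_1^{-\lambda}\cL f_1^\lambda)$. For $\lambda<1$ this is the mean of a continuous function of $\nu$. Its value at $\pi_v^2$ decreases to $-\theta\Phi(v)$ as $\lambda\downarrow0$. The left end is treated in the same way.

Let $\psi=\psi_1(t)\psi_2(X)$ be smooth, compactly supported and $[0,1]$-valued, with $\psi_2$ unimodal. Integrate over the level intervals of $\psi_2$ and against $\psi_1$. Each bond is an end bond with weight $O(1/N)$, so the $\mathfrak e$-terms of the ends are negligible. By the chain rule and local equilibrium, the entropy of an interval divided by $N$ converges in time mean to $\int I(u)\,dX$. At time zero the entropy inequality bounds that entropy by $2H(\Q|\P)+CA^2(y-x+1)$. Letting $N\to\infty$ and then $\lambda\to0$, we get
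\begin{equation}\label{local}
\limsup\frac2N\int\psi_1\,\overline D\,ds\le C\mathcal I+\iint\big(\psi_tI(u)+\psi_Xq(u)\big)+CA^2\int\psi(0,\cdot),
\end{equation}
where $\overline D$ is $\sum_iD_i(f)$ integrated over the level intervals. The choice $E_N'=E_N$ has $\mathcal I=0$ and gives (b).

\emph{Corners.} On $E_N$, Lemma \ref{corner}(a) provides a path of cost $\sigma^3rN/C$. It has at most $\exp(CrN/(\sigma W))$ possible tubes. Let $E_N'$ be the part of $E_N$ on which the most likely tube occurs, so that $\mathcal I\le Cr/(\sigma\ell^5)$. Bound the expected cost in this tube by (\ref{static}), and by (\ref{noise}) with the entropy inequality. Then apply (\ref{local}), with $\psi=1$ around the tube. This gives
\[
\sigma^3r/C\le C\ell^{-a}r/\sigma+C\ell^3\Big(\int\psi\,d\fm+\frac r{\sigma\ell^5}\Big).
\]
The first and last terms on the right are much smaller than the left side, and (c) follows.
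\end{proof}

The rest of the proof is deterministic.

\subsection{The set of large values}

We measure the widest excursion by
\[
w=\sup_{t,X,Y}\big(|h(t,X)-h(t,Y)|-\tfrac14\delta_0|X-Y|\big).
\]
It is finite, since $u(t,\cdot)$ is bounded in $L^2$ by (b). Let $G=\{|u|\ge\delta_0\}$. If $w=0$, this set is null.

Otherwise put $r_i=2^{2-i}w/\delta_0$ and $\sigma_i=c/i^2$. Then $|U_{r_0}|\le\delta_0/2$. So almost every point of $G$ is an $(r_i,2\sigma_i)$-corner for some $i\ge1$. By (c) and Fubini's theorem, for any set $B$,
\[
|G\cap B\cap\{t\ge Cw\}|\le C\sum_i\sigma_i^{-C}r_i\,\fm(B^+)\le Cw\,\fm(B^+),
\]
where $B^+$ is the $Cw$-neighbourhood of $B$. The part with $t\le Cw$ has measure at most $Cw\sup_t\int_{B_t}u^2$, where $B_t$ is the section at time $t$.

Now replace $h$ by $A^{-1}\big(h(t/A,X+b_0t/A)+a_0t/A\big)$. Replace $\Phi,I,q,\fm,w$ by
\[
\frac{\Phi(Av)-a_0-b_0Av}{A^2},\qquad\frac{I(Av)}{A^2},\qquad\frac{q(Av)-b_0I(Av)}{A^3},\qquad\frac\fm{A^2},\qquad\frac wA,
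\]
and keep the same letters. From now on constants do not depend on $A$. The equation in (a) and the definition of $\fm$ keep their form. The initial height is $1$-Lipschitz and the initial entropy density is at most $C$. We have $|u|\le C/A$ and
\[
|\Phi(v)|\le Cv^2,\qquad I(v)\asymp v^2,\qquad|q(v)|\le C|v|^3 .
\]
On $|v|\le\delta_0/A$ we have $\Phi''\ge1/2$ and $\Phi''\asymp I''\asymp1$. The estimate above becomes
\begin{equation}\label{large}
\iint_{G\cap B}u^4\le Cw\Big(\fm(B^+)+\sup_t\int_{B_t}u^2\Big),
\end{equation}
where $B^+$ is now enlarged by $CAw$ in space and $CA^2w$ in time. All of this is invariant under $h\mapsto h(\tau t,\tau X)/\tau$, $w\mapsto w/\tau$. Suprema of integrals over $t$ are essential suprema.

Put $I(v|k)=\int_k^v(I'-I'(k))$ and $q(v|k)=\int_k^v(I'-I'(k))\Phi'$. For $|v|,|k|\le\delta_0/A$,
\begin{multline}\label{quartic}
(v-k)q(v|k)-(\Phi(v)-\Phi(k))I(v|k)\\
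=\tfrac12\int_k^v\!\!\int_k^v(\Phi'(y)-\Phi'(y'))(I'(y)-I'(y'))\,dy\,dy'\ \ge\ c(v-k)^4 .
\end{multline}

\subsection{The estimate on one scale}

Let $\mathsf L(r)=\sup_{t,X}|U_r(t,X)|$. For a constant $k_0\ge3$, chosen below, let $\Phi^*(y)=\max_{|k|\le k_0}(ky-\Phi(k))$. We take $A\le\delta_0/k_0$. Then $0\le(\Phi^*)''\le2$ and $\Phi^*(0)=0$.

\begin{lemma}\label{scale}
There are constants $\varsigma,\gamma>0$ such that the following holds for small $A$. If $\mathsf L(\varsigma)\le2$ and $w\le\varsigma$, then $\int_X^{X+1}u^2\le C$ for all $t$ and $X$. Moreover $|h-\tilde h|\le Cw^{2\gamma}$, where
\[
\tilde h(t,X)=\min_Y\Big\{h(t',Y)+(t-t')\Phi^*\Big(\frac{X-Y}{t-t'}\Big)\Big\},\qquad t'=(t-1)_+ .
\]
\end{lemma}

\begin{proof}
\emph{Energy.} Let $\vartheta$ range over the translates of $e^{-|X|}$, and put $E=\sup_{t,\vartheta}\int\vartheta u^2$. Let $cA\le\tau\le1$. Let $Z$ be the supremum of $\iint\vartheta u^4$ over $\vartheta$ and over time intervals of length $\tau$. Both $E$ and $Z$ are finite. On such an interval
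\[
\iint\vartheta|u|^3\le P:=\sqrt{E\tau Z},\qquad\int\vartheta\,d\fm\le C(E+P).
\]
By (\ref{large}), $\Gamma:=\iint_G\vartheta u^4\le Cw(E+P)$.

Let $\bar h$ be the average of $h$ over $[X,X+\varsigma]$. Then $|h-\bar h|\le M:=C\sqrt{\varsigma E}$ and $|\bar h_X|\le2$. Since $\Phi(u)\ge0$ off $G$, the derivative $\bar h_t$ is bounded above by the average of $Cu^2\ind_G$. Test the entropy inequality with $\vartheta(M+\bar h-h)$:
\[
\iint\vartheta\,(uq-\Phi I)\le CM(E+P)+CP+C\sqrt{\Gamma Z}.
\]
By (\ref{quartic}) the left side is at least $c\iint\vartheta u^4-C\Gamma$. Therefore
\begin{equation}\label{Z}
Z\le C(M+1)E+C(M+1)^2E\tau .
\end{equation}
Suppose $E\ge1/\varsigma$ and take $\tau=E^{-1/2}\ge cA$. Then $Z\le C\sqrt\varsigma E^{3/2}$. So $P$ and the time average of $\int\vartheta u^2$ are both at most $C\varsigma^{1/4}E$. The entropy inequality, started from a suitable time in $[t-\tau,t]$ or from time zero, gives $E\le C+C\varsigma^{1/4}E$. This is impossible for small $\varsigma$. Hence $E\le1/\varsigma$. Now (\ref{Z}) with $\tau=1$ gives $\Gamma\le Cw$ on unit time intervals.

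\emph{Upper bound.} We have $|h(t,X)-h(t,Y)|\le2|X-Y|+C$, the function $h(0,\cdot)$ is $1$-Lipschitz, and $\Phi^*(y)\ge3|y|-C$. So the optimal speed $y$ in the definition of $\tilde h$ is bounded independently of $k_0$. Choose $k_0$ so large that $y\in\Phi'([-k_0,k_0])$. Then
\[
h_t+yh_X\le\Phi^*(y)+Cu^4\ind_G .
\]
Integrate over a strip of width $\lambda\le1$ around the optimal segment. By the energy bound, $h\le\tilde h+C\sqrt\lambda+Cw/\lambda$.

\emph{Lower bound.} Fix $(t,X)$ and put
\[
\zeta(s,Y)=\tilde h(t,X)-C\lambda-(t+\lambda-s)\,\Phi^*\Big(\frac{X-Y}{t+\lambda-s}\Big).
\]
With $k=\zeta_Y$ we have $\zeta_s+\Phi(k)=0$, $|k|\le k_0$ and $|k_Y|\le2/(t+\lambda-s)$. The function $g=\zeta-h$ is nonpositive at time $t'$, and also where $|Y-X|\ge C$. Since $I(u|k)\asymp(u-k)^2=g_Y^2$, the relative entropy inequality \cite{D} gives
\begin{align*}
\partial_sI(u|k)+\partial_Yq(u|k)&\le-I''(k)k_Y\big(\Phi(u)-\Phi(k)-\Phi'(k)(u-k)\big)\\
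&\le\frac{C}{t+\lambda-s}\,I(u|k).
\end{align*}
Test it with $g_+$. The derivatives of $g$ produce minus the left side of (\ref{quartic}). This is nonpositive off $G$ and at most $Cu^4$ on $G$. Gronwall's lemma gives $\int g_+g_Y^2\le C\lambda^{-C}w$, so $\max g_+^3\le C\lambda^{-C}w$. Thus
\[
h(t,X)\ge\tilde h(t,X)-C\lambda-C(\lambda^{-C}w)^{1/3}.
\]
In both bounds take $\lambda$ to be a small power of $w$, or let $\lambda\to0$ if $w=0$.
\end{proof}

\subsection{End of proof}

Suppose $w>0$. By scaling, Lemma \ref{scale} says the following. If $\mathsf L(\varsigma\tau)\le2$ and $w\le\varsigma\tau$, then each $h(t,\cdot)$ is within $C\tau(w/\tau)^{2\gamma}$ of a function which is $1$-Lipschitz or has second derivative at most $2/\tau$.

We claim that $\mathsf L(r)\le2$ for all dyadic $r\ge Kw$, where $K$ is a large constant. For large $r$ we have $\mathsf L(r)\le1$ by the $L^2$ bound. Assume the claim above scale $r$. Take $\tau\asymp r(r/w)^\gamma$ with $\varsigma\tau\ge2r$ dyadic. At each time, either $|U_r|\le1+C(w/r)^\gamma$, or
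\[
U_r(X+r)-U_r(X)\le C(w/r)^\gamma\quad\text{for all }X.
\]
The mean of these two slopes is $U_{2r}(X)$. So in the second case each value of $U_r$ is bounded from below and from above by values of $U_{2r}$, with the same error. In both cases
\[
\mathsf L(r)\le\max(1,\mathsf L(2r))+C(w/r)^\gamma .
\]
The errors sum to $CK^{-\gamma}\le1$, which proves the claim.

Now use the energy bound of Lemma \ref{scale} with $\tau\asymp Kw$. For small $A$,
\[
|h(t,X)-h(t,Y)|\le C|X-Y|+C\sqrt{w|X-Y|}\le\frac{\delta_0}{4A}|X-Y|+CAw .
\]
By the definition of $w$ this says $w\le CAw$, which is false for small $A$. So $w=0$. Lemma \ref{scale}, on a scale larger than $t$, then shows that $h(t,\cdot)$ is given by the Hopf--Lax formula from time zero. The data lie in an interval on which the flux is convex, so $u$ is the entropy solution. \qed

\section{Proof of Theorem \ref{t2}}

\subsection{Reductions and notation}

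Put $\eps=N^{-\beta}$ and $\cH=\eps^2N$, which is a positive power of $N$. The macroscopic variables are
\[
t=\frac{\eps s}N,\qquad X=\frac{x-b_0s}N,\qquad\sh=\frac{h+a_0s}{\eps N}.
\]
Let $h_0(X)=\int_0^Xu_0$ and $h^*(t,X)=\min_Y\{h_0(Y)+(X-Y)^2/(2t)\}$.

The initial density exceeds $e^{M\cH}$ with probability $O(1/M)$. After conditioning, we may therefore assume that it is at most $e^{C\cH}$. This bound persists in time. By Hoeffding's inequality, outside an event of probability $e^{-\cH}$,
\begin{equation}\label{modulus}
|\sh(t,X)-\sh(t,Y)|\le C\sqrt{|X-Y|}
\end{equation}
for all lattice points, at any given polynomial number of times. Conditioning once more, we may assume that $\sh(0,\cdot)\to h_0$ locally uniformly and surely. By (\ref{modulus}) and summation by parts, it suffices to prove $\sh(t,X)\to h^*(t,X)$ in probability at each point.

Fix $T$ and a large $K$. Let $\tau\le T$ be the macroscopic value of the first integer time at which $\sup_{|X|\le K}|\sh|\ge K$, or $T$ if there is none. Outside an event of superpolynomially small probability, which we disregard, $|\sh|\le K+1$ on $[0,\tau]\times[-K,K]$.

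We let an observer collect a little information. The $\sigma$-field $\cG_s$ records $\tau$ once it has occurred. It also records the past values of $\sh(t\wedge\tau,X)$ on a grid of mesh about $1/\log N$ in $[0,T]\times[-K,K]$. It changes only at integer times, and its total Shannon entropy is $O(\log^3N)=o(\cH)$.

At time $s$, let $\cF_x$ be generated by $\cG_s$, the height at the left end of the system and the spins $\eta_y$, $y<x$. Let $f_x\pi$ be the conditional law of $\eta_x$ given $\cF_x$, and let $\nu=\nu_x$ be that of $(\eta_x,\eta_{x+1})$. Define
\begin{gather*}
m=\nu(z_1),\qquad V=\nu((z_1-m)(z_2-m)),\qquad\nu_{m,V}=\pi_m^2+\tfrac V2\,\partial_m^2(\pi_m^2),\\
\omega=\|\nu-\pi^2\|,\qquad\rho=\|\nu-\nu_{m,V}\|,\qquad d=\|\nu-\Pi\nu\|^2 .
\end{gather*}
Note that $\Pi\nu_{m,V}=\nu_{m,V}$. For a quantity $Y_x(t)$ write
\[
\av Y=\E\int_0^\tau\frac1N\sum_{|x|\le N^2}Y_x(t)\,dt .
\]

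Consider the law of the left height and the spins, given $\cG_s$. The product of counting measure and the measures $\pi$ is invariant for these variables. The relative entropy with respect to it decreases at a rate at least $\sum_xD_x$. Its upward jumps add up to at most the Shannon entropy of $\cG$. The left height has Shannon entropy $O(\log N)$. Hence
\begin{equation}\label{budget}
\sup_s\E\sum_x\pi(\mathfrak e(f_x))+\E\int\sum_xD_x\,ds\le C\cH,
\end{equation}
where again $\mathfrak e(y)=y\log y-y+1$. By Pinsker's inequality and (A),
\begin{equation}\label{basic}
\av{\omega^2}\le C\eps^2,\qquad\av d\le C\eps^3/N=o(\eps^4).
\end{equation}

\subsection{Cutoff}

Call a site \emph{bad} if $\omega>\delta:=1/\log N$, and \emph{good} otherwise.

\begin{lemma}\label{bad}
$\av{\ind_{\rm bad}}\le\eps^5\log^CN$.
\end{lemma}

\begin{proof}
Use Lemma \ref{corner}(b) with $J=[-\delta_0,\delta_0]$ and $\sigma=\log^{-4}N$, for dyadic $r$ from $k=\ell^6$ to $R\asymp\cH\log^5N$. By Hoeffding's inequality and the density bound, $|U_R|\le\delta^2/2$ outside a negligible event. So a point with $|U_k|\ge\delta^2$ is a corner on one of these scales. After time $CR/\sigma$, the expected space-time volume of such points is therefore at most $\cH^2\log^CN$.

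Apply Lemma \ref{block} to the block of length $k$ starting at $x$, given $\cF_x$. If $x$ is bad, then either the conditional probability of $|U_k|\ge\delta^2$ for this block exceeds $\delta^2$, or its conditional Dirichlet form exceeds $\delta^4/k^2$. By Markov's inequality and (\ref{budget}), the expected volume of bad points after time $CR/\sigma$ is at most $\cH^2\log^CN$. The earlier times contribute the same order, since at each time the expected number of bad sites is $O(\cH/\delta^2)$. Multiplication by $\eps/N^2$ gives the lemma.
\end{proof}

\subsection{Weighted entropy}

Let $\psi(s,x,h)\ge0$ vanish near the ends of the system. We evaluate it at the midpoint of each step: $\psi_x=\psi(s,x,h(x-1)+z/2)$, regarded as a function of the spin at $x$. Put
\[
\Sigma_x[\psi]=\pi(\psi_x\mathfrak e(f_x)),\qquad
G_x=\psi_x\log f_x-\pi(\psi_x(f_x-1)),\qquad
J_x=\pi(\psi_x\varphi\,(f_x-1)).
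\]
Then $\Sigma_x=\E(G_x|\cF_x)$. If $f_x$ is replaced in $G_x$ by another function, this conditional mean decreases.

This has two consequences. First, the time dependence of $f_x$ does not contribute to the derivative of $\E G_x$. Second, a move on a bond that lies entirely to the left of $x$ makes a nonpositive contribution. Indeed its rate is $\cF_x$-measurable, it leaves $\psi_x$ unchanged, and it only replaces $f_x$ by another function. The differentiation is legitimate because the rates are bounded, the left height has Poisson tails, and between integer times a state of positive probability leads only to such states.

Let $\psi=\Psi(t,X,\sh)$, so that $\partial_s\psi=\frac\eps N\Psi_t+a_0\psi_h-b_0\psi_x$. Add the telescoping sum of the $\E J_x$. Between integer times,
\begin{equation}\label{deriv}
\frac d{ds}\E\sum_x\Sigma_x[\psi]\le\E\sum_x\Big(\cR(\nu_x)+\frac\eps N\Sigma_x[\Psi_t]\Big),
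\end{equation}
where, with the two sites of the bond labelled $1$ and $2$,
\[
\cR(\nu)=\nu\Big(\cL(G_1+G_2)-J_2+J_1+\tfrac12(\Sigma_1+\Sigma_2)[a_0\psi_h-b_0\psi_x]\Big).
\]
We allow $\Psi$ to depend on $\cG_{s-}$, provided it is continuous in time. When $\cG$ grows, $\E\sum\Sigma_x$ increases by at most $\|\psi\|_\infty$ times the information received, since Jensen's inequality applies to each term. These jumps are $o(\cH)$ in total. We may also stop at $\tau$.

\begin{lemma}\label{expand}
For every $\nu$ we have $\cR\le C\|\nabla\psi\|_\infty$. Put
\[
\cB(m,V)=\tfrac1{12}(m^4+3m^2V+3V^2),\qquad Y=m^2+|V|+\rho .
\]
For small $\omega$,
\begin{align*}
\chi\cR\le{}&\psi_x\big(\tfrac13m^3+\tfrac12mV+O(Y^2+|m|\rho)\big)+\psi_h\big(\cB(m,V)+O(\omega Y^2+Y\rho)\big)\\
&+C|\psi_{hh}|\,\omega Y+C\omega^2\big(\|\psi_{xx}\|_\infty+\|\psi_{xh}\|_\infty+\|\nabla^3\psi\|_\infty\big).
\end{align*}
Here the subscripts on $\psi$ are derivatives, taken at the middle of the bond and at the height to its left.
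\end{lemma}

\begin{proof}
The expression $\cR$ is linear in $\psi$. Write $f=f_1f_2$ for the density of $\nu$. For $\psi=1$, the inequality $\log y\le y-1$ and (B) give $\nu(\cL\log f)\le\nu(\varphi_2-\varphi_1)$, that is, $\cR\le0$. For general $\psi$ subtract its least relevant value. The first assertion follows because $\log f_i$ is bounded above and $\nu|\log f_i|$ is bounded.

Near $\pi^2$, the function $\cR$ is smooth in $\nu$. By (B), the first variation of $\nu(\cL(G_1+G_2))$ at $\pi^2$ equals that of $\nu(J_2-J_1)$. So $\cR$ vanishes to second order at $\pi^2$, for every $\psi$. Expand $\psi$ by Taylor's formula. The remainder gives the last term in the lemma. It remains to compute the coefficients $\cR_x$, $\cR_h$ and $\cR_{hh}$.

\emph{First variations.} Let $l_i=\log f_i$ and $m_2=\nu(z_2|\eta_1)$, and put $Z=z_1l_2-z_2l_1-m_2$. For $\psi=h$, with the left height taken as zero, $G_1+G_2=\frac12((z_1+z_2)\log f+Z)$ up to a constant. Also
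\[
\nu\big(\cL((z_1+z_2)\log f)\big)=\nu\big((z_1+z_2)(\varphi_2-\varphi_1)\big)+O(d),\qquad d\le C\rho^2 .
\]
Up to $O(\rho^2)$ we therefore have
\begin{align*}
\cR_x&=\tfrac12\nu\big(\cL(l_2-l_1)-\varphi_1-\varphi_2-b_0\log f\big),\\
\cR_h&=\tfrac12\nu\big(\cL Z-z_1\varphi_2-z_2\varphi_1+a_0\log f\big).
\end{align*}
Vary $\nu$ at $\pi_m^2$ in a direction $\dot\nu$. Put $\dot m=\dot\nu(z_1+z_2)/2$ and $\tilde\varphi=\varphi-\pi_m(\varphi)$. At $\pi_m^2$ we have $\cL(l_2-l_1)=2\theta j$ and $\cL Z=2Fj$. By (B), the variations of the four functions $l_2-l_1$, $z_1l_2$, $-z_2l_1$, $-m_2$ under $\cL$ contribute, in this order,
\[
\dot\nu(\varphi_1+\varphi_2),\qquad\dot\nu(z_1\tilde\varphi_2),\qquad m\dot\nu(\tilde\varphi_1),\qquad\dot\nu(\tilde\varphi_1(z_2-m)).
\]
Thus
\[
\dot\cR_x=\theta(\dot\nu(j)-b_0\dot m),\qquad\dot\cR_h=F\dot\nu(j)+(a_0\theta-\pi_m(\varphi))\dot m .
\]
The coefficients are $O(m)$ and $O(m^2)$, respectively. Use $dF=m\,d\theta$, $d\pi_m(\varphi)=\Phi\,d\theta$ and $\theta=m/\chi+O(m^2)$. Integration along the curve $\pi_m^2$ gives
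\[
\chi\cR_x=m^3/3+O(m^4),\qquad\chi\cR_h=m^4/12+O(|m|^5).
\]
In the direction of $V$ we have $\dot m=0$ and $\dot\nu(j)=\Phi''(m)/2$. This gives the terms $mV/2$ and $m^2V/4$.

\emph{The coefficient of $V^2$ in $\cR_h$.} Let $g=\pi'/\pi=z/\chi$ and $\tilde g=\pi''/\pi$, with derivatives in the density at $0$. Put $n=\pi(\tilde g^2)$. The functions $1,g,\tilde g$ are orthogonal, and $g^2=\tilde g+\kappa g+1/\chi$ for a constant $\kappa$. For $\nu=\nu_{0,V}$ we have $f=1+Vp$, with $p=g_1g_2+\frac12(\tilde g_1+\tilde g_2)$. By (B), $\nu(\cL Z)=\pi^2((\varphi_2-\varphi_1)fZ)$.

Write $Z=z_1\log f-(z_1+z_2)l_1-Vg_1/f_1$. The coefficient of $V^2$ in $fZ$ is
\[
\tfrac\chi2g_1p^2-\chi(g_1+g_2)\big(\tfrac12p\tilde g_1-\tfrac18\tilde g_1^2\big)-g_1\big(g_1g_2+\tfrac12\tilde g_2\big).
\]
Up to constants, its conditional means given the second and the first spin are
\[
\tfrac\kappa2g^2+\tfrac12g\tilde g-\big(\tfrac{\chi n}8+\tfrac1\chi\big)g
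\qquad\text{and}\qquad
\tfrac\kappa2g^2+\big(\tfrac{\chi n}8+\tfrac1{2\chi}\big)g .
\]
We have $\pi(\varphi g)=a_0/\chi$. Differentiating $\Phi(v)=\pi_v(\varphi(z-v))$ twice gives $\pi(\varphi g\tilde g)=1/\chi+2a_0/\chi^2$. Also $\pi^2(p^2)=\chi^{-2}+n/2$. So the coefficient of $V^2$ in $\cR_h$ is
\[
\frac12\Big(\frac1{2\chi}-\frac{a_0}{2\chi^2}-\frac{a_0n}4\Big)+\frac{a_0}4\Big(\frac1{\chi^2}+\frac n2\Big)=\frac1{4\chi}.
\]

\emph{The coefficient $\cR_{hh}$.} It vanishes to second order at $\pi^2$. So it suffices to show that it has no $m^2$ term on the curve $\pi_m^2$. Take $\psi=e^{\lambda h}$ and put $M=\pi_m(e^{\lambda z})$. On this curve, (B) gives
\[
\cR=(M-1)\big(\mathrm{Cov}(\varphi,G_1)-J_1\big)-\Sigma_1\big(\mathrm{Cov}(\varphi,e^{\lambda z})-\tfrac12\lambda a_0(1+M)\big).
\]
The factors $\mathrm{Cov}(\varphi,G_1)-J_1$ and $\Sigma_1$ are $O(m^2)$. At $\lambda=0$ they equal $q(m)$ and $I(m)$. Hence the coefficient of $\lambda^2m^2$ is $\frac\chi2\cdot\frac{b_0}{2\chi}-\frac1{2\chi}\cdot\frac{\chi b_0}2=0$.
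\end{proof}

\subsection{The a priori estimate}

On good sites put $\sm=m/\eps$, $\sV=V/\eps^2$ and $\sr=\rho/\eps^2$. On bad sites let them be zero. Let $\vartheta_0$ be a smooth cutoff which is supported in $[-\frac12,\frac12]$ and equals $1$ near $0$. Put $\mathsf w=\vartheta_0(X/N)/(1+\sh^2/K^2)$, evaluated at the height to the left of the site.

\begin{lemma}\label{apriori}
$\av{\mathsf w(\sm^4+\sV^2)}\le CK+o(1)$, with $C$ independent of $K$, and $\av{\mathsf w\sr^2}\to0$.
\end{lemma}

\begin{proof}
Let $\mathcal X=\av{\mathsf w(\sm^4+\sV^2+\sr^2)}$. Put $\Delta_x=f_x\pi-\pi_{m_x}$, with the Euclidean norm, and
\[
y^2=\E(|\Delta_{x+1}-\Delta_x|^2\,|\,\cF_x),\qquad\bar\rho=\|\nu-\pi_m^2\|\le C\min(\omega,|V|+\rho).
\]
We claim that $\rho\le C(y+\sqrt d+\bar\rho^2)$ on good sites. Linearize at $\pi_m^2$ in a direction $g\pi_m^2$ which preserves total mass and $m$. Suppose that the linear parts of $\nu-\Pi\nu$ and of $\Delta_{x+1}-\Delta_x$ vanish. The first condition makes $g$ a function of $z_1+z_2$. The second says that its two-body part is a function of $\eta_1$ times $z_2-m$. By symmetry this part is a multiple of $(z_1-m)(z_2-m)$. Subtract the corresponding multiple of $\partial_m^2(\pi_m^2)$. What remains is additive and depends only on $z_1+z_2$, so it is affine, and the two constraints make it zero. Thus the kernel is exactly the direction of $V$, and the claim follows.

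On a good site $|\Delta_x|\le C\bar\rho$, and $\Delta_{x+1}-\Delta_x$ has conditional mean $O(\sqrt d+\bar\rho^2)$. Therefore
\[
y^2\le\E(|\Delta_{x+1}|^2-|\Delta_x|^2\,|\,\cF_x)+C\bar\rho(\sqrt d+\bar\rho^2).
\]
Multiply by $\mathsf w$ and sum by parts. The increments of $\mathsf w$ are at most $C\mathsf w/(\eps N)+CN^{-2}$, and each bad site contributes $O(1)$. By (\ref{basic}), Lemma \ref{bad} and $\bar\rho\le C\delta$, we obtain $\av{\mathsf w\sr^2}\le o(1)(1+\mathcal X)$.

Now integrate (\ref{deriv}) with $\Psi=\vartheta_0(X/N)\int_\sh^\infty(1+y^2/K^2)^{-1}dy$, and divide by $\cH$. The initial value is at most $CK$ and the final value is nonnegative. We have $\psi_h=-\mathsf w/(\eps N)$, so the $\psi_h$-term of Lemma \ref{expand} gives $-\av{\mathsf w\cB(\sm,\sV)}+o(1)(1+\mathcal X)$. The $\psi_{hh}$-term is $O(\sqrt{\mathcal X}/\cH)$. The $\psi_x$-term and the Taylor remainder tend to zero by (\ref{basic}). Bad sites give $O(\eps\log^CN)$. Since $\cB(m,V)\ge c(m^4+V^2)$, the lemma follows.
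\end{proof}

\subsection{Three macroscopic relations}

Put $\sj=\frac12(\sm^2+\sV)$, $\sq=\frac13\sm^3+\frac12\sm\sV$ and $\sB=\cB(\sm,\sV)$. Let $\Psi\ge0$ and $\Upsilon$ be smooth functions of $(t,X,\sh)$ which are supported in $|X|<K$. They may depend on $\cG_{s-}$, with bounds uniform in $N$. Let $\mathcal S_\Psi(t)$ be $\chi\cH^{-1}\E\sum_x\Sigma_x$, evaluated at $t\wedge\tau$. Then, uniformly in $t_1<t_2$,
\begin{align}
\mathcal S_\Psi\big|_{t_1}^{t_2}&\le\av{\ind_{[t_1,t_2]}(\tfrac12\Psi_t\sm^2+\Psi_X\sq+\Psi_h\sB)}+o(1),\label{E}\\
\E\int\Upsilon\,dX\Big|_{t_1\wedge\tau}^{t_2\wedge\tau}&=\av{\ind_{[t_1,t_2]}(\Upsilon_t-\Upsilon_h\sj)}+o(1),\label{L1}\\
\E\Big(\frac1N\sum_x(\Upsilon_X+\Upsilon_hm/\eps)\,\Big|\,\cG_s\Big)&=O(1/\cH).\label{L2}
\end{align}
Relation (\ref{E}) follows from (\ref{deriv}) and Lemmas \ref{bad}--\ref{apriori}. For the other two, let $\upsilon$ be $\Upsilon$ in microscopic variables. Relation (\ref{L2}) is the Taylor expansion of the identity
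\[
\sum_x\big(\upsilon(x,h(x-1)+z_x)-\upsilon(x-1,h(x-1))\big)=0 .
\]
For (\ref{L1}), add $b_0$ times this identity to the derivative of $\E\sum_x\upsilon(x,h(x))$, and expand at $h(x-1)$. The $\upsilon_x$-terms cancel. The coefficient of $\upsilon_h$ is $a_0+b_0m-\nu(j)$, which on good sites is $-\eps^2\sj+O(\omega Y+\rho)$. The coefficient of $\upsilon_{hh}$ is $\frac12\nu(\cL z_1^2+b_0z_1^2)+a_0m$. It vanishes at $\pi^2$ because $\pi(\varphi z^2)=\chi b_0$, so it is $O(\omega)$. After rescaling, this term and all higher ones are $O(1/\cH)$.

\subsection{The covariance vanishes}

\begin{lemma}\label{Vzero}
$\av{|\sV|\ind_{|X|<K}}\to0$.
\end{lemma}

\begin{proof}
In this proof $\sh$ is stopped at $\tau$, and all spatial norms are local in $(-K,K)$.

\emph{A limit of the heights.} Let $t_1$ be a grid time. Apply (\ref{L1}) to a cutoff times $(\sh-\zeta)^2$, where $\zeta$ is a spatial mollification of the profile recorded at $t_1$. Use the Schwarz inequality and Gronwall's lemma, and then remove the mollification by (\ref{modulus}). With Lemma \ref{apriori} this gives
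\begin{equation}\label{time}
\E\|\sh(t_2)-\sh(t_1)\|_2^2\le C(t_2-t_1)\av{\ind_{[t_1,t_2]}\mathsf w\sj^2}+o(1).
\end{equation}
So $\sh$ is tight in $L^2(dt\,dX)$, and it is asymptotically equal to the step function of the recorded values. Pass to a subsequence along which $(\sh,\tau)$ converges in law, and call the limit $(h,\tau)$. By (\ref{time}), $h_t\in L^2(\P\otimes dt\,dX)$. Spatial increments of $\sh$ differ from sums of $m/(\eps N)$ by martingales in $x$ of variance $O(1/\cH)$. So Lemmas \ref{bad} and \ref{apriori} give $h_X\ind_{t<\tau}\in L^4$.

\emph{An algebraic identity.} Let $\zeta$ be the recorded step function, mollified on scale $r$ with a kernel that uses only past times. Put $k=\zeta_X$, $v=\sm-k$ and $e=\zeta_t+k^2/2$. Expanding, we find
\begin{equation}\label{alg}
\sB-\tfrac12\zeta_t\sm^2-k\sq=\mathcal P+\lambda_1(\sm-\zeta_X)+\lambda_2(\sj+\zeta_t),
\end{equation}
where $\lambda_1=\frac13k^3+ek$, $\lambda_2=-\frac12k^2-2e$ and
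\[
\mathcal P=2\Big(e+\frac{v^2+2\sV}8\Big)^2+\frac{5v^4+12v^2\sV+12\sV^2}{96}\ \ge\ \frac{\sV^2}{20}.
\]

Let $\vartheta(t,X)\ge0$ be a smooth cutoff in $(0,T)\times(-K,K)$. Given $\gamma>0$, choose a smooth $\Theta$ with $0\le\Theta\le3\gamma$, $0\le\Theta'\le1$ and $\Theta'=1$ on $[-\gamma,\gamma]$. Relation (\ref{E}) with $\Psi=\vartheta\,\Theta(\zeta-\sh)$ gives
\[
\av{\vartheta\Theta'\,(\sB-\tfrac12\zeta_t\sm^2-k\sq)}\le C\gamma+o(1).
\]
Apply (\ref{L2}) to $\vartheta\lambda_1\sh$ and (\ref{L1}) to $\vartheta\lambda_2\sh$. As $N\to\infty$, the bracket of $\vartheta$ times the last two terms of (\ref{alg}) tends to
\[
\E\iint_{t<\tau}\vartheta\,\big(\lambda_1(h_X-\zeta_X)-\lambda_2(h_t-\zeta_t)\big).
\]
As $r\to0$ we have, on $\{t<\tau\}$, $\zeta_X\to h_X$ in $L^4$ and $\zeta_t\to h_t$ in $L^2$. Hence $\lambda_1$ converges in $L^{4/3}$ and $\lambda_2$ in $L^2$, and the expression tends to zero.

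The factor $\Theta'$ does not change this conclusion. It differs from $1$ only where $|\zeta-\sh|>\gamma$, and the measure of this set tends to zero. Its contribution vanishes by H\"older's inequality, Lemma \ref{apriori} and the uniform integrability of $|\lambda_1|^{4/3}$ and $\lambda_2^2$. So $\av{\vartheta\Theta'\sV^2}\le C\gamma$ in the iterated limit. It follows that $\limsup\av{\vartheta|\sV|}\le C\sqrt\gamma$. Let $\gamma\to0$ and remove $\vartheta$ by Lemma \ref{apriori}.
\end{proof}

\subsection{End of proof}

Apply (\ref{L1}) to $\sqrt{1+\sh^2}$ times a cutoff in $|X|\le1$. By Lemma \ref{apriori}, its expected integral at time $\tau$ is at most $C\sqrt K+o(1)$. On $\{\tau<T\}$ the integral is at least $cK$, by (\ref{modulus}). Hence
\begin{equation}\label{tau}
\limsup_N\P(\tau<T)\le CK^{-1/2}.
\end{equation}

Fix $t_1\in(0,T)$; all brackets below run over $[0,t_1\wedge\tau]$. Let $\Theta$ be smooth, bounded and nondecreasing, and let it vanish exactly on $(-\infty,0]$. Put $\Theta_1(y)=\int_0^y\Theta$. We compare $\sh$ with parabolic solutions $\zeta$ of $\zeta_t+\zeta_X^2/2=0$, and write $k=\zeta_X$, $v=\sm-k$. For large $K$ the weights below vanish near $|X|=K$ when $|\sh|\le K+1$, so they may be cut off there.

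\emph{Upper bound.} Let $\zeta=c+(X-Y)^2/(2(t+\sigma))$, where $c$ is chosen so that $\zeta(0,\cdot)>h_0$. Put $\Upsilon=\Theta_1(\sh-\zeta)/(t+\sigma)$. Add (\ref{L1}) for $\Upsilon$ and the time integral of (\ref{L2}) for $k\Upsilon$:
\[
\E\int\Upsilon(t_1\wedge\tau)\,dX=-\Big\langle\frac{\Theta\,(v^2+\sV)}{2(t+\sigma)}\Big\rangle+o(1)\le o(1).
\]
By (\ref{modulus}) and (\ref{tau}), $\sh(t_1,X)\le\zeta(t_1,X)+o(1)$ in probability. Let $\sigma\to0$ and $c\to h_0(Y)$, and minimize over $Y$. This gives $\sh\le h^*+o(1)$.

\emph{Lower bound.} Let $t_0>t_1$, $c<h^*(t_0,X_0)$ and $\zeta=c-(X-X_0)^2/(2(t_0-t))$. Then $\zeta(0,\cdot)<h_0$. Put $\kappa=(t_0-t)^2$. With $\Theta$ and $\Theta_1$ evaluated at $\zeta-\sh$, let
\[
\Psi=\kappa\Theta,\qquad\Upsilon=\kappa\big(k_X\Theta_1+\tfrac12k^2\Theta\big),\qquad\Xi=\tfrac13k^3\Psi-(\kappa k)_t\Theta_1 .
\]
The entropy inequality for one spin gives $\chi\eps^{-2}\pi(\mathfrak e(f_x))\ge km/\eps-k^2/2-O(\eps)$. Together with (\ref{L2}) for $\kappa k\Theta_1$, this yields
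\[
\mathcal S_\Psi(t_1)\ge\E\int\Upsilon(t_1\wedge\tau)\,dX-o(1).
\]
Both functionals vanish at time zero. Direct expansion gives
\begin{multline*}
\tfrac12\Psi_t\sm^2+\Psi_X\sq+\Psi_h\sB-(\Upsilon_t-\Upsilon_h\sj)-(\Xi_X+\Xi_h\sm)\\
=-\tfrac12(t_0-t)\,\Theta v^2-\kappa\Theta'\,\cB(v,\sV)+O\big((1+|\sm|)|\sV|\big).
\end{multline*}
By (\ref{E})--(\ref{L2}), the bracket of the left side is at least $-o(1)$. The error term tends to zero by Lemmas \ref{apriori} and \ref{Vzero} and H\"older's inequality. Since $\cB\ge0$, we get $\av{\Theta v^2}\to0$. Now (\ref{L1}) gives
\[
\E\int\Theta_1(t_1\wedge\tau)\,dX=\av{\Theta\,(kv+\tfrac12v^2+\tfrac12\sV)}+o(1)\longrightarrow0 .
\]
By (\ref{modulus}) and (\ref{tau}), $\sh(t_1,X_0)\ge c-o(1)$ in probability. Let $c\uparrow h^*(t_0,X_0)$ and $t_0\downarrow t_1$. This gives $\sh\ge h^*-o(1)$ and proves Theorem \ref{t2}. \qed

\begin{thebibliography}{99}
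\bibitem{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada: Euler hydrodynamics of one-dimensional attractive particle systems. {\sl Ann. Probab.} {\bf 34} (2006)
\bibitem{BCJS} E.N. Barron, P. Cannarsa, R. Jensen, C. Sinestrari: Regularity of Hamilton--Jacobi equations when forward is backward. {\sl Indiana Univ. Math. J.} {\bf 48} (1999)
\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy: {\sl Real Algebraic Geometry.} Springer, 1998
\bibitem{D} C.M. Dafermos: The second law of thermodynamics and stability. {\sl Arch. Rational Mech. Anal.} {\bf 70} (1979)
\bibitem{DOW} C. De Lellis, F. Otto, M. Westdickenberg: Minimal entropy conditions for Burgers equation. {\sl Quart. Appl. Math.} {\bf 62} (2004)
\bibitem{DS} P. Diaconis, L. Saloff-Coste: Comparison techniques for random walk on finite groups. {\sl Ann. Probab.} {\bf 21} (1993)
\bibitem{Fo} H. F\"ollmer: Time reversal on Wiener space. {\sl Lecture Notes in Math.} {\bf 1158}, Springer, 1986
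\bibitem{F} J. Fritz: Entropy pairs and compensated compactness for weakly asymmetric systems. {\sl Adv. Stud. Pure Math.} {\bf 39} (2004)
\bibitem{FT} J. Fritz, B. T\'oth: Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. {\sl Comm. Math. Phys.} {\bf 249} (2004)
\bibitem{KL} C. Kipnis, C. Landim: {\sl Scaling Limits of Interacting Particle Systems.} Springer, 1999
\bibitem{K} E. Kosygina: The behavior of the specific entropy in the hydrodynamic scaling limit. {\sl Ann. Probab.} {\bf 29} (2001)
\bibitem{LO} X. Lamy, F. Otto: On the regularity of weak solutions to Burgers equation with finite entropy production. arXiv:1704.07633
\bibitem{LF} P.G. LeFloch: Kinetic relations for undercompressive shock waves. Physical, mathematical, and numerical issues. arXiv:1002.2950
\bibitem{P} E.Yu. Panov: Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy. {\sl Math. Notes} {\bf 55} (1994)
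\bibitem{R} F. Rezakhanlou: Hydrodynamic limit for attractive particle systems on $\Z^d$. {\sl Comm. Math. Phys.} {\bf 140} (1991)
\bibitem{S} T. Sepp\"al\"ainen: Perturbation of the equilibrium for a totally asymmetric stick process in one dimension. {\sl Ann. Probab.} {\bf 29} (2001)
\bibitem{T} L. Tartar: Compensated compactness and applications to partial differential equations. {\sl Heriot-Watt Symposium IV}, Pitman, 1979
\bibitem{TV} B. T\'oth, B. Valk\'o: Between equilibrium fluctuations and Eulerian scaling: perturbation of equilibrium for a class of deposition models. {\sl J. Stat. Phys.} {\bf 109} (2002); arXiv:math/0201016
\bibitem{XZ} L. Xu, L. Zhao: Equilibrium perturbations for stochastic interacting systems. {\sl Electron. J. Probab.} {\bf 28} (2023); arXiv:2206.01959
\bibitem{Y} H.-T. Yau: Relative entropy and hydrodynamics of Ginzburg--Landau models. {\sl Lett. Math. Phys.} {\bf 22} (1991)
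\end{thebibliography}
\end{document}
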